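\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Uniform observability and its failure for the diffusion equation with rapidly oscillating coefficients in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether the diffusion equation with a smooth periodic conductivity $A(x/\e)$ is observable, or equivalently null controllable, uniformly as $\e\to0$. This is known in one space dimension. We prove it for all conductivities in dimension two and for scalar conductivities in every dimension, in any time and from any set of positive measure. In each dimension $N\ge3$ we construct a smooth matrix conductivity for which it is false: the cost is at least $\exp(e^{c/\e})$. The positive results rest on a reduction to an elliptic equation and on the propagation of smallness for gradients, applied in each period cell. The counterexample rests on a doubly exponentially decaying eigenfunction of a periodic operator in a half-cylinder.
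\end{abstract}

\noindent\textbf{Keywords.} Unique continuation, Observability, Periodic homogenization, Measurable set, Diffusion equation.

\medskip
\noindent\textbf{AMS Subject Classifications.} 35B27, 35B60, 35K10, 93B07.

\tableofcontents

\section{Introduction}

Let $N\ge2$ and let $A$ be a smooth $\Z^N$-periodic function on $\R^N$ whose values are real symmetric positive definite matrices. For small $\e>0$, consider
\begin{equation}\label{eq}
\begin{cases}
\partial_tu-\dv\big(A(x/\e)\nabla u\big)=0&\text{in }\Omega\times(0,\infty),\\
u=0&\text{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)=u_0\in L^2(\Omega).
\end{cases}
\end{equation}
We call $\Omega$ \emph{regular} if it is a bounded connected open set with $C^2$ boundary, either in $\R^N$ or in $\T^{N-1}\times\R$, where $\T=\R/\Z$. In the second case $1/\e$ is an integer.

We call $A$ \emph{conformally flat} if there is a smooth diffeomorphism $\Psi$ of $\R^N$, with $\Z^N$-periodic Jacobian matrix, such that $D\Psi\,A\,D\Psi^T$ is a scalar matrix at each point. Scalar conductivities $A=a(\cdot)I$ have this property. When $N=2$, every $A$ has it, because every Riemannian metric on $\T^2$ is conformal to a flat one.

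We write $\|f\|_S$ for the norm of $L^2(S)$, and $\|f\|=\|f\|_\Omega$. The Dirichlet realization of $-\dv(A(x/\e)\nabla)$ is $H_\e$, and $X_\lambda$ is the span of its eigenfunctions with eigenvalues at most $\lambda$. For a ball $\B$, the ball $\kappa\B$ has the same center and $\kappa$ times the radius. The positive constants $C,c$ may change from line to line and never depend on $\e$ or $\lambda$. The notation $a\asymp b$ means $ca\le b\le Ca$.

\subsection{Main results}

\begin{theorem}\label{T1}
Let $\Omega$ be regular and let $\omega\subset\Omega$ have positive measure. Assume that $A$ is conformally flat, for instance that $N=2$ or that $A$ is scalar. There are $C,\e_0>0$, depending only on $A,\Omega,\omega$, such that for $\e\le\e_0$ and $T>0$ every solution of \eqref{eq} satisfies
\[
\|u(T)\|\le Ce^{C/T^9}\,\|u(T)\|_\omega^{1/2}\,\|u_0\|^{1/2}.
\]
\end{theorem}

\begin{theorem}\label{T2}
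In the setting of Theorem \ref{T1}, there is $C=C(A,\Omega,\omega)$ such that for $\e\le\e_0$, $T>0$ and every set $E\subset(0,T)$ of positive measure,
\[
\|u(T)\|\le Ce^{C/|E|^9}\int_E\|u(t)\|_\omega\,dt .
\]
\end{theorem}

\begin{theorem}\label{T3}
For every $N\ge3$ there is a smooth periodic conductivity $A$ with the following property. Let $\Omega=(0,1)^N$ or $\Omega=\T^{N-1}\times(0,1)$. Let $T>0$, $d\in(0,1)$ and $\omega=\Omega\cap\{x_N>d\}$. There is $c>0$ such that, whenever $1/\e$ is a large integer, \eqref{eq} has a nonzero solution with
\[
\|u(T)\|\ge\exp\big(e^{c/\e}\big)\sup_{0\le t\le T}\|u(t)\|_\omega .
\]
\end{theorem}

Some comments on these statements follow.

\begin{remark}
By duality, Theorem \ref{T2} shows that any $u_0$ can be driven to zero at time $T$ by a source supported in $\omega\times(0,T)$ whose norm in $L^\infty(0,T;L^2)$ is at most $Ce^{C/T^9}\|u_0\|$, for all $\e\le\e_0$. Together with Theorem \ref{T3}, it shows that uniform null controllability holds for all smooth periodic conductivities and all regular domains exactly when $N\le2$.
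\end{remark}

\begin{remark}
For H\"older continuous coefficients and $N\ge3$, a compactly supported eigenfunction \cite{Fi} can destroy controllability for each fixed $\e$. In Theorem \ref{T3} the coefficients are smooth, unique continuation holds, and it is the uniformity that fails.
\end{remark}

\begin{remark}
We do not claim that the exponent $9$ is optimal. The solutions in Theorem \ref{T3} concentrate at a flat face of $\Omega$. We do not know whether the same failure occurs in a ball.
\end{remark}

\subsection{Motivation and novelty}

For fixed $\e$, observability from open sets is classical \cite{LR,FI}, but the constants depend on the Lipschitz norm of the coefficients, which is of order $1/\e$. Approximate controls are known to behave well under homogenization \cite{Zu1}. L\'opez and Zuazua \cite{LZ} proved uniform null controllability in one dimension, where it now also follows from the theory for measurable coefficients \cite{AE}; see also \cite{BT}. The question in several dimensions goes back to \cite{LZ}; see the survey \cite{Zu2}. Tebou \cite{Te} obtained a multidimensional result at the price of an additional control. To our knowledge the question itself has remained open.

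The uniform estimates available in several dimensions do not reach the short scales that null controllability involves. The three-ball and two-sphere one-cylinder inequalities of \cite{KZ,KZZ,Zh,AKS} carry a remainder or a restriction on the growth of the solution. The result of \cite{LS} for waves concerns low frequencies.

Our starting point is the method of Duan, Yu and Zhang \cite{DYZ} for equidistributed sets. They reduce the problem to an elliptic equation in one more variable, following \cite{LO,Lin}. They then apply the theorem of Logunov and Malinnikova \cite{LM} on a hyperplane, sum over a tiling by cubes to get an inequality at one time, and conclude with a telescoping series. A related use of \cite{LM} appears in \cite{BM}. We take the period cells as tiles, so that the constants are independent of $\e$. This replaces $\omega$ by a union of whole cells, on which periodicity can be exploited.

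To go from these cells to $\Omega$ we separate low and high frequencies, as in \cite{LZ}, where the high-frequency cost $\exp(C\e^{-4/3})$ already appears. The low frequencies must therefore be treated beyond $\lambda=\e^{-4/3}$, and up to the boundary. We do this with an interior three-ball inequality in which the two outer radii are very close, so that no boundary layer has to be computed. Our use of finite differences comes from \cite{MS,AKS}.

The counterexample passes a solution from one Fourier mode to the next. This device is due to Pli\'s \cite{Pl}; see also \cite{Me,Fi}. Krymskii, Logunov and Pagano \cite{KLP} used it to obtain doubly exponential decay in a cylinder, with coefficients that are not periodic along the axis. For abstract time-periodic parabolic equations, see \cite{EKZ}. In a periodic medium, the change of coefficients made for one transfer acts on all the other transfers as well. The main point of Section \ref{S5} is that the infinitely many resulting conditions can be met at once.

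\subsection{Plan of this paper}

Section \ref{S2} contains the local estimates. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. Section \ref{S5} is independent of the others. The Appendix contains a corrector computation.

\section{Some auxiliary lemmas}\label{S2}

In Sections \ref{S2}--\ref{S4}, $\Omega$ is regular, functions are real-valued unless stated otherwise, and $\e$ is small in terms of $A,\Omega,\omega$. For $f\in X_\lambda$ we use the elliptic extension in the form of \cite{JL},
\[
V(\cdot,s)=H_\e^{-1/2}\sinh\big(sH_\e^{1/2}\big)f .
\]
Both $V$ and $V_s$ are annihilated in $\Omega\times\R$ by $\mathcal L_\e=\dv_x(A(x/\e)\nabla_x)+\partial_s^2$, and
\begin{equation}\label{ext}
V(\cdot,0)=0,\qquad V_s(\cdot,0)=f,\qquad \|V_s(\cdot,s)\|\le e^{|s|\sqrt\lambda}\|f\|.
\end{equation}
Caccioppoli's inequality and the De Giorgi--Moser local bound hold for $\mathcal L_\e$ uniformly in $\e$.

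\subsection{From a measurable set to a cube}

Fix a density point $x_0\in\omega$ and $r\le1/3$ with $B_{3r}(x_0)\subset\Omega$. Let $Q\subset B_{r/2}(x_0)$ be a cube with center $x_0$ and side $b$ such that $|\omega\cap Q|>\frac34|Q|$. The small number $b$ is fixed in Lemma \ref{cube}.

The \emph{cells} are the sets $\e(k+Y)$, where $k\in\Z^N$ and $Y=[0,1)^N$. For small $\e$, the cube $Q$ lies in a cube $Q_\e\subset B_r(x_0)$ made of $m^N$ cells, with $b\le m\e\le b+2\e$ and $|\omega\cap Q_\e|\ge\frac34|Q_\e|$. A cell of $Q_\e$ is \emph{good} if $\omega$ fills at least half of it. At least $m^N/2$ cells are good. Let $\omega_\e$ be their union.

The first lemma is the argument of \cite{DYZ} at the scale $\e$.

\begin{lemma}\label{cell}
There is $\theta\in(0,1)$ such that, for $f\in X_\lambda$,
\[
\sup_{|s|\le\e}\|V_s(\cdot,s)\|_{\omega_\e}\le Ce^{C\e\sqrt\lambda}\|f\|_\omega^\theta\|f\|^{1-\theta}.
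\]
\end{lemma}

\begin{proof}
Let $\B\subset\R^{N+1}$ be the ball with center $0$ and radius $N+1$. We use the following case of \cite[Theorem 5.1]{LM}. If $\mathcal L_1g=0$ in $3\B$, and $S\subset Y$ has measure at least $1/4$, then
\[
\sup_\B|\nabla g|\le C\Big(\sup_{S\times\{0\}}|\nabla g|\Big)^\theta\Big(\sup_{2\B}|\nabla g|\Big)^{1-\theta},
\]
with $C$ and $\theta$ depending only on $A$.

For a good cell $Y_k=\e(k+Y)$, take $g(y,s)=\e^{-1}V(\e(k+y),\e s)$. Since $g$ vanishes for $s=0$, we have $|\nabla g|=|g_s|$ there. Also $\sup_{2\B}|\nabla g|\le C\|g\|_{3\B}\le C\|g_s\|_{3\B}$. By Chebyshev's inequality, $|g_s(\cdot,0)|\le2\e^{-N/2}\|f\|_{\omega\cap Y_k}$ on a subset of $Y$ of measure at least $1/4$. Hence, for $|s|\le\e$,
\[
\|V_s(\cdot,s)\|_{Y_k}^2\le C\big(\|f\|^2_{\omega\cap Y_k}\big)^\theta\big(\e^{-1}\|V_s\|^2_{(\e k,0)+3\e\B}\big)^{1-\theta}.
\]
Sum over the good cells, and use H\"older's inequality, the bounded overlap of the balls, and \eqref{ext}.
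\end{proof}

Next comes a discrete Remez inequality. For a function $v$ on $\Z^N$, put $\mathsf D_jv(k)=v(k+e_j)-v(k)$.

\begin{lemma}\label{remez}
Let $I=\{0,\dots,m-1\}^N$, let $S\subset I$ have at least $\rho m^N$ points, and let $1\le n\le2^{1-N}\rho m$ be an integer. Then, with $C=C(N,\rho)$,
\[
\max_I|v|\le C^n\Big(\max_S|v|+\frac{m^n}{n!}\max_j\max_I|\mathsf D_j^nv|\Big).
\]
\end{lemma}

\begin{proof}
Let $N=1$. By Newton's formula, $v$ differs on $I$ from a polynomial $p$ of degree less than $n$ by at most $\frac{m^n}{n!}\max_I|\mathsf D^nv|$. The set $S$ contains $n$ points with consecutive gaps at least $q=\lfloor\rho m/n\rfloor\ge\rho m/(2n)$. Lagrange interpolation at these points gives
\[
\max_I|p|\le\frac{(2m/q)^{n-1}}{(n-1)!}\max_S|p|\le e^{4n/\rho}\max_S|p| .
\]
This proves the case $N=1$.

For $N>1$, at least $\rho m^{N-1}/2$ lines parallel to $e_1$ contain at least $\rho m/2$ points of $S$. Apply the case $N=1$ on these lines, and then the case $N-1$ on each slice where $k_1$ is constant.
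\end{proof}

\begin{lemma}\label{cube}
If $b$ is small enough, then for $f\in X_\lambda$ and integers $1\le n\le c/\e$,
\[
\|f\|_Q\le C^n\|f\|_{\omega_\e}+Ce^{\sqrt\lambda-n}\|f\| .
\]
\end{lemma}

\begin{proof}
Let $\mathsf D_j$ now act on functions of $(x,s)$ with step $\e e_j$. By periodicity it maps solutions of $\mathcal L_\e W=0$ to solutions. For balls centered at $(x_0,0)$ and $\e\le r/(2n)$, Caccioppoli's inequality gives
\[
\|\mathsf D_jW\|_{B_\varrho}\le\e\|\nabla W\|_{B_{\varrho+\e}}\le C\e n\|W\|_{B_{\varrho+r/n}} .
\]
We use this $n$ times between the radii $2r$ and $3r$, starting from $W=V_s$. The local bound and \eqref{ext} then give
\[
\frac{m^n}{n!}\sup_{Q_\e}|\mathsf D_j^nf|\le C(Cb)^ne^{\sqrt\lambda}\|f\|,
\]
where $C$ does not depend on $b$.

Fix $y\in Y$ and let $v(k)=f(\e(k+y))$. By Chebyshev's inequality, at least $m^N/4$ good indices $k$ satisfy $|v(k)|^2\le4m^{-N}\sum_{k'\text{ good}}|v(k')|^2$. Apply Lemma \ref{remez} to this set, with $\rho=1/4$, and choose $b$ so small that the resulting remainder is at most $Ce^{\sqrt\lambda-n}\|f\|$. Squaring and integrating in $y$ gives the lemma.
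\end{proof}

\subsection{Three-ball inequalities}

Let $w(z)=|z|\exp\big(-\int_0^{|z|}(1-e^{-t})\,dt/t\big)$. On the unit ball we have $c|z|\le w\le|z|$ and $\partial_{|z|}\log w\ge1/3$. The Carleman estimate of \cite[Lemma 3.15]{BK} (see also \cite{BKl}) implies, in any dimension,
\begin{equation}\label{carl}
\tau^{3/2}\|w^{-\tau}g\|_{B_1}\le C\|w^{-\tau}\Delta g\|_{B_1},\qquad g\in C_0^\infty(B_1\setminus\{0\}),\quad\tau\ge C .
\end{equation}
We state its consequences as lower bounds. In the next two lemmas, $0<\vartheta,\kappa\le1/4$ and $\ell\ge\log(1/\vartheta)$.

\begin{lemma}\label{3a}
Let $G=(G_j)_{j\ge0}$ be a sequence of smooth functions in a ball $\B$ of radius $R$, with $|\Delta G|\le M|G|$ pointwise in the $\ell^2$ norm. If $\|G\|_\B\le1$ and $\|G\|_{(1-\vartheta)\B}\ge e^{-\ell}$, then
\[
\|G\|_{\kappa\B}\ge\kappa^{\,C(\ell/\vartheta+(MR^2)^{2/3})}.
\]
\end{lemma}

\begin{proof}
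By scaling, let $\B=B_1$. Put $\tau=C_1(\ell/\vartheta+M^{2/3})$ with $C_1$ large. Take a cutoff $\chi$ equal to $1$ for $\kappa/2\le|z|\le1-\vartheta/2$ and supported in $\kappa/4\le|z|\le1-\vartheta/4$. Apply \eqref{carl} to each $\chi G_j$ and sum the squares. The term $\chi\Delta G$ is absorbed, and the commutator is bounded by Caccioppoli's inequality. We obtain
\begin{equation}\label{3ball}
\|G\|_{(1-\vartheta)\B}\le\kappa^{-C\tau}\|G\|_{\kappa\B}+C\tau^2e^{-\vartheta\tau/12}\|G\|_\B .
\end{equation}
Since $\tau^2e^{-\vartheta\tau/24}\le C\vartheta^{-2}\le Ce^{2\ell}$, the last term is at most $e^{-\ell}/2$ when $C_1$ is large.
\end{proof}

The version for $\mathcal L_\e$ uses the following fact, proved in the Appendix. Let $\zeta_\delta$ be a standard even mollifier on $\R^{N+1}$ at scale $\delta\ge\e$. There is a constant positive definite matrix $\bar A$, depending only on $A$, such that every solution of $\mathcal L_\e W=0$ satisfies
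\begin{equation}\label{moll}
\big|\big(\dv_x(\bar A\nabla_x)+\partial_s^2\big)(\zeta_\delta*W)(z)\big|\le C\e^2\delta^{-4}\,\frac1{|B_\delta|}\int_{B_\delta(z)}|W| .
\end{equation}
In \eqref{moll} and in Lemmas \ref{3b} and \ref{low}, balls and distances refer to the norm $(\bar A^{-1}x\cdot x+s^2)^{1/2}$. For this norm the operator on the left of \eqref{moll} is the Laplacian.

\begin{lemma}\label{3b}
Let $\mathcal L_\e W=0$ in a ball $\B$ of radius $R$, and let $\ell/\vartheta\le c(R/\e)^{4/5}$. If $\|W\|_\B\le1$ and $\|W\|_{(1-\vartheta)\B}\ge e^{-\ell}$, then $\|W\|_{\frac14\B}\ge e^{-C\ell/\vartheta}$.
\end{lemma}

\begin{proof}
By scaling, let $R=1$, and measure $z$ from the center of $\B$. Put $\tau=C_1\ell/\vartheta$ with $C_1\ge24$ large, and $\delta=c_0/\tau$ with $c_0$ small. By the hypothesis we may assume that $\e^2\tau^{5/2}$ is as small as we like and that $\delta\ge\e$. Set
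\[
\mathcal A=\{\tfrac18\le|z|\le1-\tfrac\vartheta2\},\qquad
\mathcal A'=\{\tfrac1{32}\le|z|\le\tfrac14\}\cup\{1-\tfrac{3\vartheta}4\le|z|<1\},
\]
and $I=\|w^{-\tau}W\|_{\mathcal A}$, $I'=\|w^{-\tau}W\|_{\mathcal A'}$, $W_\delta=\zeta_\delta*W$.

On $\mathcal A\cup\mathcal A'$ the weight changes by a bounded factor over distances $3/\tau\le\vartheta/8$. For $z\in\mathcal A$, Caccioppoli's inequality gives
\[
\|W-W_\delta\|_{B_{1/\tau}(z)}\le\delta\|\nabla W\|_{B_{2/\tau}(z)}\le Cc_0\|W\|_{B_{3/\tau}(z)} .
\]
Summing over a covering with bounded overlap, and fixing $c_0$, we get
\[
I\le2\|w^{-\tau}W_\delta\|_{\mathcal A}+I'.
\]
Now apply \eqref{carl} to $\chi W_\delta$, where $\chi=1$ on $\mathcal A$ and $\chi$ is supported in $\frac1{16}\le|z|\le1-\frac\vartheta4$. By \eqref{moll},
\[
\tau^{3/2}\|w^{-\tau}W_\delta\|_{\mathcal A}\le C\e^2\tau^4(I+I')+C\tau^2I' .
\]
Hence $I\le C\tau^{1/2}I'$. This gives \eqref{3ball} for $W$ with $\kappa=1/4$, and we conclude as before.
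\end{proof}

With $\vartheta=\kappa=1/4$, either lemma transfers a lower bound from $B_{R/4}(z)$ to $B_{R/4}(z')$ if $|z-z'|\le R/2$ and $B_R(z')$ lies in the domain. Applied in $B_{R/3}(z)$, it transfers the bound to $B_{R/12}(z)$. We call these operations \emph{elementary steps}. Each multiplies $\ell$ by a constant and, in the case of Lemma \ref{3a}, adds $C(MR^2)^{2/3}$.

\section{Proof of Theorem \ref{T1}}\label{S3}

We prove a spectral inequality in two ranges of $\lambda$. In both, $f\in X_\lambda$ and $\|f\|=1$. Hardy's inequality gives $\|f/\dist(\cdot,\partial\Omega)\|\le C\sqrt\lambda$, so
\begin{equation}\label{hardy}
\|f\|_{\{\dist(\cdot,\partial\Omega)\ge c\lambda^{-1/2}\}}\ge\tfrac12 .
\end{equation}
The first lemma holds for every $A$.

\begin{lemma}\label{low}
If $2\le\lambda\le\e^{-3/2}$, then $\|f\|_\omega\ge e^{-CL}$, where $L=\lambda^{21/40}$.
\end{lemma}

\begin{proof}
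We have $L\le\e^{-63/80}$ and $63/80<4/5$. For small $\e$, Lemma \ref{3b} therefore applies whenever $R\le1$ and $\ell/\vartheta\le CRL$. By \eqref{ext}, $\|V\|_\B\le e^{R\sqrt\lambda}$ for each ball $\B\subset\Omega\times\R$ of radius $R\le1$ centered on $\{s=0\}$.

\smallskip
\textit{Step 1. Leaving the boundary.}
By \eqref{hardy} there is $x_1$ with $|f(x_1)|\ge c$ and $\dist(x_1,\partial\Omega)\ge c\lambda^{-1/2}$. Let $r_0\le1$ be a small radius for which $\Omega$ satisfies the interior ball condition, and put $R_0=\min\{\dist(x_1,\partial\Omega),r_0\}$. There are balls
\[
\B_0\subset\B_1\subset\dots\subset\B_{20}\subset\Omega\times\R
\]
centered on $\{s=0\}$, the first at $(x_1,0)$, whose radii $R_j$ form a geometric progression from $R_0$ to $r_0$. Its ratio is at most $C\lambda^{1/40}$. We claim that
\begin{equation}\label{claim}
\|V\|_{\frac14\B_j}\ge e^{-C_jR_jL},\qquad0\le j\le20 .
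\end{equation}

The local bound for $V_s$ and Caccioppoli's inequality give $\|V\|_{\frac14\B_0}\ge cR_0^{(N+3)/2}$. Since $R_0L\ge c\lambda^{1/40}$, this proves \eqref{claim} for $j=0$, with $C_0$ large.

Assume \eqref{claim} for $j$. We have $\frac14\B_j\subset(1-\vartheta)\B_{j+1}$ with $\vartheta=R_j/(4R_{j+1})$. Apply Lemma \ref{3b} to $e^{-R_{j+1}\sqrt\lambda}V$ in $\B_{j+1}$, with $\ell=C_jR_jL+R_{j+1}\sqrt\lambda$. Here $\ell\ge\log(1/\vartheta)$ and
\[
\ell/\vartheta\le4C_jR_{j+1}L+C\lambda^{1/40}R_{j+1}\sqrt\lambda\le CR_{j+1}L .
\]
This proves \eqref{claim} for $j+1$.

\smallskip
\textit{Step 2. Reaching the cube.}
Fix a small $r_1$ such that $\B=B_{6r_1}(x_0,0)$ meets $\{s=0\}$ inside $Q$. A bounded number of elementary steps, starting from $\frac14\B_{20}$, gives $\|V\|_{B_{r_1}(x_0,0)}\ge e^{-CL}$. Since $V$ is odd in $s$, a bound of the same form holds for $V^+=V1_{\{s>0\}}$.

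We pass to the Cauchy data as in \cite{ARRV}. Let $v\in H_0^1(\B)$ solve $\mathcal L_\e v=f\,\delta_{\{s=0\}}$. By the trace theorem, $\|v\|_\B\le C\|f\|_Q$. The function $V^+-v$ is a solution in $\B$, with norm at most $Ce^{\sqrt\lambda}$. Either $v$ or $V^+-v$ has norm at least $e^{-CL}$ on $B_{r_1}(x_0,0)$. In the second case, one elementary step gives such a bound on $B_{r_1}(x_0,-2r_1)$, where $V^+-v=-v$. In both cases $\|f\|_Q\ge e^{-CL}$.

\smallskip
\textit{Step 3. Reaching $\omega$.}
Apply Lemma \ref{cube} with $n=\lceil C'L\rceil\le c/\e$ and $C'$ large. It gives $\|f\|_{\omega_\e}\ge e^{-CL}$. Lemma \ref{cell} with $s=0$ completes the proof.
\end{proof}

\begin{lemma}\label{high}
If $A$ is conformally flat and $\lambda\ge\e^{-2}$, then
\[
\|f\|_\omega\ge\exp\big(-C\lambda^{2/3}\log^2\lambda\big).
\]
\end{lemma}

\begin{proof}
\textit{Step 1. A differential inequality.}
Let $F=((2\lambda)^{-j}H_\e^jf)_{j\ge0}$. Then $\|F\|\le2$, and pointwise $|F|\ge|f|$ and $|H_\e F|\le2\lambda|F|$.

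Put $z=\Psi_\e(x)=\e\Psi(x/\e)$ and $\Omega'=\Psi_\e(\Omega)$. In these coordinates, $H_\e$ equals $-|\det D\Psi|\dv_z(a\nabla_z)$, where $a\asymp1$ is scalar and $|\Delta_z\sqrt a|\le C\e^{-2}$. Let $G=c\sqrt a\,F$, with $c$ such that $\|G\|_{\Omega'}\le1$. From
\[
\Delta(\sqrt a\,F)=a^{-1/2}\dv(a\nabla F)+(\Delta\sqrt a)F
\]
we get $|\Delta G|\le C\lambda|G|$ in $\Omega'$.

The maps $\Psi_\e^{\pm1}$ have bounded first derivatives, and second derivatives $O(1/\e)$. Hence $\Omega'$ satisfies the interior ball condition with a radius $R_1=c\e$. Since $D\Psi$ is periodic, there is an invertible matrix $\Gamma$ with $|\Psi_\e(x)-\Gamma x|<C_0\e$. Consequently,
\begin{equation}\label{shrink}
B_\varrho(z)\subset\Gamma\Omega\quad\Longrightarrow\quad B_{\varrho-C_0\e}(z)\subset\Omega' .
\end{equation}
If $\Omega\subset\T^{N-1}\times\R$, both $\Psi_\e$ and $\Gamma$ take values in one flat cylinder, and nothing changes.

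\smallskip
\textit{Step 2. Propagation to a good cell.}
By \eqref{hardy} and a covering argument, there is a ball $\B\subset\Omega'$ of radius $c\lambda^{-1/2}\le R_1$ with $\|G\|_{\frac14\B}\ge c\lambda^{-N/4}$. It lies in a ball $\B'\subset\Omega'$ of radius $R_1$. We apply Lemma \ref{3a} in $\B'$ with $\vartheta\asymp(\e\sqrt\lambda)^{-1}$. Since
\[
\e\sqrt\lambda\log\lambda+(\e^2\lambda)^{2/3}\le C\e\lambda^{2/3},
\]
this gives $\|G\|_{\frac14\B'}\ge\exp(-C\e\lambda^{2/3})$.

If necessary, make a bounded number of elementary steps with radii $\asymp\e$ along the image of an inner normal to $\partial\Omega$. We obtain a point $z_1$ with
\[
B_{4C_0\e}(z_1)\subset\Gamma\Omega,\qquad\|G\|_{B_{2C_0\e}(z_1)}\ge\exp(-C\e\lambda^{2/3}).
\]
The first of these balls lies in a ball $B_{r_0}(z_2)\subset\Gamma\Omega$ of fixed radius. By \eqref{shrink}, Lemma \ref{3a} applies in $B_{r_0-C_0\e}(z_2)$ with $\vartheta\asymp\e$; note that $\e\lambda^{2/3}\ge\e^{-1/3}\ge\log(1/\vartheta)$. Thus
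\[
\|G\|_{B_{r_0/4}(z_2)}\ge\exp(-C\lambda^{2/3}).
\]

A bounded number of elementary steps with radii $\asymp1$ moves the center to the image of the center of a good cell. A last use of Lemma \ref{3a}, with $\kappa=c\e$, gives
\[
\|F\|_{\omega_\e}\ge e^{-J},\qquad J=C\lambda^{2/3}\log\lambda .
\]

\smallskip
\textit{Step 3. From $F$ to $f$.}
The $j$th component of $F$ has norm at most $2^{-j}$. Hence $\|\lambda^{-j}H_\e^jf\|_{\omega_\e}\ge e^{-J}/2$ for some $j\le2J+1$.

The function $\Xi(\zeta)=\cosh\big(\zeta(H_\e/\lambda)^{1/2}\big)f|_{\omega_\e}$ is entire, with values in the complex space $L^2(\omega_\e)$. Its norm is at most $e^{|\zeta|}$, and $\Xi^{(2j)}(0)=\lambda^{-j}H_\e^jf$. By Cauchy's inequality, its norm is at least $e^{-CJ\log J}$ somewhere in the closed unit disc. By the two-constants theorem in $\{|\zeta|<2\}\setminus[-1,1]$, the same holds, with a larger $C$, at some $\zeta\in[-1,1]$. For this $\zeta$ we have $\Xi(\zeta)=V_s(\cdot,s)$ with $|s|\le\lambda^{-1/2}\le\e$. Now apply Lemma \ref{cell}.
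\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
For $\e^{-3/2}\le\lambda\le\e^{-2}$, use $X_\lambda\subset X_{\e^{-2}}$, Lemma \ref{high}, and
\[
\e^{-4/3}\log^2(1/\e)\le\lambda^{8/9}\log^2\lambda\le C\lambda^{9/10}.
\]
Together with Lemmas \ref{low} and \ref{high}, this gives
\begin{equation}\label{spec}
\|f\|\le Ce^{C\lambda^{9/10}}\|f\|_\omega\qquad\text{for all }\lambda\ge0,\ f\in X_\lambda .
\end{equation}
Apply \eqref{spec} to the projection $f$ of $u(T)$ on $X_\lambda$. We have $\|u(T)-f\|\le e^{-\lambda T}\|u_0\|$ and $C\lambda^{9/10}\le\lambda T/2+C'T^{-9}$. Therefore
\[
\|u(T)\|\le Ce^{C/T^9}\big(e^{\lambda T/2}\|u(T)\|_\omega+e^{-\lambda T/2}\|u_0\|\big).
\]
Choose $\lambda\ge0$ with $e^{\lambda T}=\|u_0\|/\|u(T)\|_\omega$, or let $\lambda\to\infty$ if the denominator vanishes.\qed

\section{Proof of Theorem \ref{T2}}\label{S4}

We use the telescoping series method of \cite{PW,DYZ}, dividing time according to the measure of $E$ as in \cite{WZ}. Let $q=(2/3)^{1/9}$, and choose $T=t_0>t_1>\cdots$ with
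\[
|E\cap(t_{j+1},t_j)|=\delta_j:=(1-q)q^j|E| .
\]
Let $E_j$ be the later half, in measure, of $E\cap(t_{j+1},t_j)$. Then $t-t_{j+1}\ge\delta_j/2$ for $t\in E_j$.

Put $K_j=C(3/2)^j(1+|E|^{-9})$. If $C$ is large, then $2/\delta_j\le e^{K_j}$ and, by Theorem \ref{T1},
\[
\|u(t_j)\|^2\le\|u(t)\|^2\le e^{2K_j}\|u(t)\|_\omega\|u(t_{j+1})\|,\qquad t\in E_j .
\]
Average over $E_j$. With $a_j=e^{-6K_j}\|u(t_j)\|$ and $O_j=\int_{E_j}\|u(t)\|_\omega\,dt$, the result is $a_j^2\le O_ja_{j+1}$. Hence $a_j-a_{j+1}\le O_j$. Since $a_j\to0$, summation gives $a_0\le\int_E\|u(t)\|_\omega\,dt$.\qed

\section{Proof of Theorem \ref{T3}}\label{S5}

We first work with a potential. Points of $\R^3$ are written $(x_1,x_2,z)$.

\begin{proposition}\label{decay}
There are an integer $p$, a smooth $p$-periodic function $\alpha:\R\to[1,64]$, and smooth real functions $\mathcal V$ on $\R^3$ and $\varphi\not\equiv0$ on $\{z\ge0\}$, with the following properties. Both $\mathcal V$ and $\varphi$ are $2\pi$-periodic in $x_1$ and $x_2$. In each of these variables $\mathcal V$ is even and $\varphi$ is odd. The function $\mathcal V$ is $p$-periodic in $z$. Finally, with $P=\partial_1^2+\alpha(z)\partial_2^2+\partial_z^2$,
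\[
P\varphi=\mathcal V\varphi,\qquad\varphi|_{z=0}=0,\qquad|\varphi|\le C\exp(-e^{cz}).
\]
\end{proposition}

\subsection{A chain of modes}

Let $p=2\nu+1$. We first choose $\nu$ large, and then a large power of two $M_0$. In the estimates of the construction, constants do not depend on $M_0$, $n$ or $\xi$. The \emph{class} of an integer $n$ is its residue $i\in\{0,\dots,2\nu\}$ modulo $p$. Put
\[
J_0=[0,\tfrac34],\qquad J_n=[n-\tfrac34,n+\tfrac34]\quad(n\ge1).
\]
Choose $\alpha$ smooth, $p$-periodic, and locally constant outside the intervals $|z-n|\le1/8$, as in the following table. The table also defines integers $M_n$ and frequencies $\xi^n$.
\[
\begin{array}{c|c|c|c}
\text{class of }n&\alpha\text{ on }|z-n|\le3/4&\xi^n&M_{n+1}\\\hline
0&\text{equal to }1&(M_n,1)&M_n/2\\
\text{odd}&\text{increases from }1\text{ to }64&(1,M_n)&4M_n\\
\text{even, nonzero}&\text{decreases from }64\text{ to }1&(M_n,1)&M_n/2
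\end{array}
\]
Thus $M_n\ge M_0/2$ and $M_{n+p}=2^{\nu-1}M_n$. For a pair $\xi$ of positive integers, let
\[
\phi_\xi=\sin(\xi_1x_1)\sin(\xi_2x_2),\qquad\mu_\xi(z)=\big(\xi_1^2+\alpha(z)\xi_2^2\big)^{1/2}.
\]

Fix a smooth function $\mathsf v$, positive on $(0,\infty)$, equal to $\sinh\zeta$ on $[0,\frac12]$ and to $e^{-\zeta}$ on $[1,\infty)$. Put $\mu=(M_0^2+1)^{1/2}$ and $v_0(z)=\mathsf v(\mu z)$. The function $v_0''/v_0-\mu^2$ is smooth and supported in $[\frac1{2\mu},\frac1\mu]$. Let $U$ be its $p$-periodic extension, so that $|U|\le CM_0^2$.

For $n\ge1$, let $v_n$ solve
\[
v_n''=(\mu_{\xi^n}^2+U)v_n\quad\text{on }J_n,
\]
with $r_n:=-v_n'/v_n$ equal to $\mu_{\xi^n}$ at the right endpoint. The difference $y=r_n-\mu_{\xi^n}$ satisfies $y'=(2\mu_{\xi^n}+y)y-\mu_{\xi^n}'-U$. Integrating from right to left, we get $|y|\le\max|\mu'_{\xi^n}+U|/\min\mu_{\xi^n}$. Hence
\begin{equation}\label{ric}
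|r_n-\mu_{\xi^n}|\le
\begin{cases}C&\text{if }p\nmid n,\\ CM_0^2/M_n\le M_n/100&\text{if }p\mid n,\end{cases}
\end{equation}
provided $\nu$ is large. In particular $r_n\asymp M_n$, and $v_n$ has no zeros. We normalize by $v_{n+1}(n+\frac12)=v_n(n+\frac12)$.

On $J_n\cap J_{n+1}$, the pair $(\mu_{\xi^n},\mu_{\xi^{n+1}})$ equals $(M_n,M_n/2)$ or $(8M_n,4M_n)$ up to bounded errors. So $r_n-r_{n+1}\ge M_n/4$ there, and for $n\ge0$,
\begin{equation}\label{gap}
\begin{aligned}
v_{n+1}&\le e^{-M_n/32}v_n&&\text{on }[n+\tfrac14,n+\tfrac38],\\
v_n&\le e^{-M_n/32}v_{n+1}&&\text{on }[n+\tfrac58,n+\tfrac34].
\end{aligned}
\end{equation}
Each solution $v_n\phi_{\xi^n}$ of $P-U$ can thus be cut off where a neighbor is exponentially larger. We shall remove all the cutoff errors with one periodic potential.

\subsection{The linearized problem}

For a function $h(z)$ on $J_n$,
\[
(P-U)(v_nh\phi_\xi)=v_n\big(h''-2r_nh'-Dh\big)\phi_\xi,\qquad D=\mu_\xi^2-\mu_{\xi^n}^2 .
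\]
For $n\ge1$, we call $\xi$ \emph{$n$-resonant} if $D$ takes both positive and negative values on $J_n$. For $n=p,2p,\dots$ there is no such $\xi$. On $J_0$ the function $D$ is a constant integer, and we call $\xi$ \emph{$0$-resonant} if $D\le0$.

Fix smooth $p$-periodic functions $\psi_i$ with values in $[0,1]$. For $i\ne0$, the function $\psi_i$ equals $1$ for $|z-i|\le\frac15$ and is supported in $|z-i|<\frac14$ modulo $p$. The function $\psi_0$ is the periodic extension of $\psi(\mu z)$, for a fixed nonzero $\psi\in C_0^\infty(0,\frac12)$. On $J_n$, the only one of them that does not vanish is the one indexed by the class of $n$.

\begin{lemma}\label{ode}
Let $n\ge0$ have class $i$. For each $\xi$ there is a linear map $g\mapsto(h,\beta)$ from $C(J_n)$ to $C(J_n)\times\R$ such that
\[
h''-2r_nh'-Dh=g+\beta\psi_i
\]
in the interior of $J_n$, with $\beta=0$ unless $\xi$ is $n$-resonant, and
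\[
M_n\sup|h|+\sup_{z\ge1/4}|h'|+|\beta|\le CM_0^2\sup|g| .
\]
\end{lemma}

\begin{proof}
Let $\sup|g|=1$ and $J_n=[z_-,z_+]$. Assume first that $n\ge1$, and write $M=M_n$. According to the table,
\[
D=\xi_1^2-M^2+\alpha(\xi_2^2-1)\quad\text{with }\alpha'\le0,
\]
or
\[
D=\xi_1^2-1+\alpha(\xi_2^2-M^2)\quad\text{with }\alpha'\ge0.
\]
So either $D\ge0$, or else $D'\le0$ and $|D|\le CM^2$. In each of the three cases below we show that
\begin{equation}\label{goal}
|\beta|\le C,\qquad|h|\le C/M,\qquad|Dh|\le CM .
\end{equation}
Then $|h''|\le CM(1+|h'|)$, and interpolation on intervals of length $c/M$ gives $|h'|\le C$.

\smallskip
\textit{Case 1: $D\ge0$.}
Solve the Dirichlet problem. The maximum principle, with the barrier $(z-z_-)/(2\min r_n)$, gives $|h|\le C/M$. It also gives $|h|\min D\le1$. Since $\max D\le64\min D+CM^2$, \eqref{goal} follows.

\smallskip
\textit{Case 2: $D\le0$ and $D\not\equiv0$.}
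Take zero Cauchy data at $z_+$. Multiplying the equation by $h'$ and integrating, we find
\begin{equation}\label{energy}
\tfrac12\big(h'^2-Dh^2\big)(z_-)+\int_{J_n}\big(2r_nh'^2-\tfrac12D'h^2\big)=-\int_{J_n}(g+\beta\psi_i)h' .
\end{equation}
All terms on the left are nonnegative. Thus $\|h'\|_{J_n}\le C/M$, which gives \eqref{goal}.

\smallskip
\textit{Case 3: $\xi$ is resonant.}
Now $U=0$ on $J_n$ and $\mu_\xi\asymp M$. The function $D$ changes sign from $+$ to $-$ at a point $z_*$ with $|z_*-n|\le1/8$. Let $Z''=\mu_\xi^2Z$, with $Z(z_-)=1$ and $Z'(z_-)=\mu_\xi(z_-)$. The argument for \eqref{ric}, run from left to right, gives $|Z'/Z-\mu_\xi|\le C$. Therefore the positive function $\gamma=v_nZ$ satisfies
\[
\gamma(z)\asymp\gamma(z_*)\exp\int_{z_*}^z(\mu_\xi-\mu_{\xi^n}).
\]
The right side is nondecreasing before $z_*$ and nonincreasing after it. Since $\psi_i=1$ for $|z-n|\le1/5$, it follows that $\int\gamma\le C\int\gamma\psi_i$. Hence $\beta:=-\int\gamma g/\int\gamma\psi_i$ is bounded.

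Take zero Cauchy data for $h$ at $z_+$. The Wronskian $(v_nh)'Z-v_nhZ'$ has derivative $\gamma(g+\beta\psi_i)$, so it vanishes at $z_-$ as well. This means that $h'=(r_n+\mu_\xi)h$ at $z_-$, and so $h'^2\ge Dh^2$ there. Again \eqref{energy} gives \eqref{goal}.

\smallskip
\textit{The interval $J_0$.}
Here we solve for $y=v_0h$, which must satisfy
\[
y''-(\mu^2+U+D)y=v_0(g+\beta\psi_0).
\]
If $D\ge1$, solve the Dirichlet problem for $y$. It is coercive, because $-\partial_z^2+\mu^2+U$ annihilates the positive function $v_0$. Comparison with $\pm v_0/D$ gives $|h|\le1/D$. Interpolation then gives $|h'|\le CM_0$ for $z\ge1/4$.

If $D\le0$, take zero Cauchy data at $z_+$. On $[1/\mu,z_+]$ we have $r_0=\mu$ and $\psi_0=0$, so the argument of Case 2 gives $M_0|h|+|h'|\le C$. On $[0,1/\mu]$, the equation has bounded coefficients in the variable $\mu z$. Hence $|y(0)|\le C$ when $\beta=0$. The term $\beta\psi_0$ adds to $y(0)$ the amount
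\[
\beta\int_{J_0}\mu_\xi^{-1}\sinh(\mu_\xi z)\,\psi_0v_0\,dz,
\]
and this integral is at least $c\mu^{-2}$. So $y(0)=0$ for a unique $\beta$, and $|\beta|\le C\mu^2$. For this $\beta$ we have $|y'|\le C\mu$ on $[0,1/\mu]$, and therefore $|y|\le Cv_0$ there.
\end{proof}

It remains to produce all the numbers $\beta$ with one potential, although all the indices $n$ of a given class see the same part of it. With $|\xi|_1=|\xi_1|+|\xi_2|$, define
\[
\begin{aligned}
\|W\|_*&=\sum_{\eta_1,\eta_2\ge0}e^{\sqrt{|\eta|_1}}|W_\eta|&&\text{for }W=\sum W_\eta\cos(\eta_1x_1)\cos(\eta_2x_2),\\
\|h\|_{(n)}&=\sum_\xi e^{\sqrt{|\xi-\xi^n|_1}}\sup_{J_n}|h_\xi|&&\text{for }h=\sum h_\xi(z)\phi_\xi .
\end{aligned}
\]
The product formulas for sines and cosines, and the subadditivity of the square root, give
\begin{equation}\label{module}
\|Wh\|_{(n)}\le\|W\|_*\|h\|_{(n)} .
\end{equation}

\begin{lemma}\label{pot}
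Let $\nu$ be large. For each $n$-resonant $\xi$ there is a real cosine polynomial $W_{n,\xi}$ such that:
\begin{enumerate}
\item[(i)] $W_{n,\xi}\phi_{\xi^n}-\phi_\xi$ contains no $n$-resonant mode;
\item[(ii)] $W_{n,\xi}\phi_{\xi^m}$ contains no $m$-resonant mode, if $m\ne n$ has the same class as $n$;
\item[(iii)] $\|W_{n,\xi}\|_*\le C(M_0M_n)^{1/2}e^{\sqrt{|\xi-\xi^n|_1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=0$, condition (ii) is empty. Take $W_{0,\xi^0}=1$. Any other resonant $\xi$ has $\xi_1<M_0$ and $\xi_2\le M_0$, and we take
\[
W_{0,\xi}=2\cos\big((M_0-\xi_1)x_1\big)\frac{\sin(\xi_2x_2)}{\sin x_2}.
\]
The only additional mode in (i) is $(2M_0-\xi_1,\xi_2)$, which is not resonant. The quotient of sines is a cosine polynomial of degree $\xi_2-1$ whose coefficients are nonnegative and have sum $\xi_2$. This gives (iii).

Let $n\ge1$ and $M=M_n$. In the odd classes we exchange the two coordinates. Then $\xi^m=(M_m,1)$ throughout the class of $n$, and $n$-resonance implies
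\begin{equation}\label{res}
\xi_1<M,\qquad\frac1{64}<\frac{\xi_2^2-1}{M^2-\xi_1^2}<64 .
\end{equation}
With $j=M-\xi_1$, this gives $\frac18\sqrt{jM}<\xi_2<12\sqrt{jM}$. Let $k_0$ be the largest integer not exceeding $\frac18\sqrt{jM}$ that has the parity of $\xi_2$. Since $M$ is large, $k_0\ge\frac19\sqrt{jM}$. Define
\[
W_{n,\xi}=2\cos(jx_1)\frac{\sin(\xi_2x_2)-\sin(k_0x_2)}{\sin x_2}
=4\cos(jx_1)\sum_k\cos(kx_2),
\]
where $k$ runs over $k_0+1,k_0+3,\dots,\xi_2-1$. We have $|\xi-\xi^n|_1=j+\xi_2-1\le13M$, so (iii) follows from $\sum_{0\le l\le L}e^{\sqrt l}\le C\sqrt Le^{\sqrt L}$.

For every $m$ in the class of $n$,
\[
W_{n,\xi}\phi_{\xi^m}=\big(\sin((M_m-j)x_1)+\sin((M_m+j)x_1)\big)\big(\sin(\xi_2x_2)-\sin(k_0x_2)\big).
\]
For $m=n$, the only one of these four modes that satisfies \eqref{res} is $\xi$. This is (i). If one of the four is $m$-resonant, then \eqref{res} for $m$ gives $j(2M_m-j)\asymp jM$. Since $0<j<M$, this forces $M_m\asymp M$, with absolute constants. For $m\ne n$, however, $M_m$ and $M$ differ by a factor of at least $2^{\nu-1}$. So (ii) holds when $\nu$ is large.
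\end{proof}

\subsection{Completion of the proof}

\noindent\textbf{Proof of Proposition \ref{decay}.}
Let $\mathcal G$ be the Banach space of sequences $g=(g_n)_{n\ge0}$, where $g_n=\sum_\xi g_{n,\xi}\phi_\xi$ with $g_{n,\xi}\in C(J_n)$, normed by
\[
\|g\|_{\mathcal G}=\sum_nM_n^{1/2}\|g_n\|_{(n)} .
\]
To $g\in\mathcal G$ we attach, linearly, potentials $W^i$ and functions $h_n=\sum_\xi h_{n,\xi}\phi_\xi$. If $\xi$ is $n$-resonant, let $(h_{n,\xi},\beta_{n,\xi})$ be given by Lemma \ref{ode} with datum $g_{n,\xi}$. Put
\[
W^i=\sum_{n\text{ of class }i}\ \sum_{\xi\ n\text{-resonant}}\beta_{n,\xi}W_{n,\xi}.
\]
If $\xi$ is not $n$-resonant, let $h_{n,\xi}$ be given by Lemma \ref{ode} with datum $g_{n,\xi}+\psi_i(W^i\phi_{\xi^n})_\xi$. Here and below, $i$ is the class of $n$. By Lemma \ref{pot}, $(W^i\phi_{\xi^n})_\xi=\beta_{n,\xi}$ for resonant $\xi$. Therefore
\begin{equation}\label{lin}
(P-U)(v_nh_n)=v_n\big(g_n+\psi_iW^i\phi_{\xi^n}\big)\quad\text{for }z\in J_n .
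\end{equation}
The two lemmas and \eqref{module} also give
\begin{equation}\label{bounds}
\sum_i\|W^i\|_*\le CM_0^3\|g\|_{\mathcal G},\qquad
M_n\|h_n\|_{(n)}+\|1_{z\ge1/4}\,\partial_zh_n\|_{(n)}\le CM_0^5\|g\|_{\mathcal G}.
\end{equation}

Put $\varphi_n=v_n(\phi_{\xi^n}+h_n)$. Let $\chi_n(z)=\chi(z-n)$, where $\chi\in C_0^\infty(-\frac34,\frac34)$ equals $1$ on $[-\frac58,\frac58]$. On $J_n$ define
\[
F_n=-[P,\chi_{n-1}]\varphi_{n-1}-[P,\chi_{n+1}]\varphi_{n+1},
\]
omitting the first term when $n=0$. Note that $\chi_nF_n=F_n$. Consider the map
\[
\mathcal T(g)_n=\psi_iW^ih_n+F_n/v_n .
\]
By \eqref{module} and \eqref{bounds}, its first term comes from a bilinear map on $\mathcal G$ of norm at most $CM_0^8\sum_nM_n^{-1/2}\le CM_0^8$. Its second term is affine in $g$. The weights in $\|\cdot\|_{(n)}$ and $\|\cdot\|_{(n\pm1)}$ differ by a factor of at most $e^{C\sqrt{M_n}}$. So \eqref{gap} and \eqref{bounds} give
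\[
\|F_n/v_n\|_{(n)}\le CM_ne^{C\sqrt{M_n}-M_n/128}\big(1+M_0^5\|g\|_{\mathcal G}\big).
\]
For large $M_0$, the constant and linear parts of $\mathcal T$ therefore have norms at most $e^{-cM_0}$. Thus $\mathcal T$ is a contraction of the ball of radius $2e^{-cM_0}$ in $\mathcal G$.

Take its fixed point, and set
\[
\mathcal V=U+\sum_i\psi_iW^i,\qquad\varphi=\sum_{n\ge0}\chi_n\varphi_n .
\]
The potential is smooth, because $\|W^i\|_*<\infty$, and it has the required symmetries. By \eqref{lin}, $(P-\mathcal V)\varphi_n=F_n$ on $J_n$. Hence, in the sense of distributions,
\[
(P-\mathcal V)\varphi=\sum_nF_n+\sum_n[P,\chi_n]\varphi_n=0\quad\text{for }z>0 .
\]
The function $\varphi$ is continuous and vanishes at $z=0$, so it is smooth up to the boundary by elliptic regularity. It is not zero, because $h_0$ is small.

Finally, $|\varphi|\le Cv(z)$, where $v=v_n$ for $|z-n|\le1/2$. The function $v$ is continuous, and $-v'/v\ge ce^{cz}$ for $z\ge1$ by \eqref{ric}. This gives the decay.\qed

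\medskip
\noindent\textbf{Proof of Theorem \ref{T3}.}
\textit{Step 1. Removing the potential.}
Let $\varrho>0$ be the ground state of $-P+\mathcal V$ on the torus $(\R/2\pi\Z)^2\times\R/p\Z$, and write $(P-\mathcal V)\varrho=\Lambda\varrho$. Since the ground state is simple, $\varrho$ is even in $x_1$ and in $x_2$. With $A_0=\operatorname{diag}(1,\alpha,1)$,
\[
-\dv\big(\varrho^2A_0\nabla(\varphi/\varrho)\big)=\Lambda\varrho^2(\varphi/\varrho).
\]

\smallskip
\textit{Step 2. Removing the density.}
Let $m_2=\int_0^p\varrho^2dz$, $m_1=\int_0^{2\pi}m_2\,dx_2$ and $m_0=\int_0^{2\pi}m_1\,dx_1$. The triangular map
\[
\Theta(x_1,x_2,z)=\Big(\frac{\int_0^{x_1}m_1}{m_0},\ \frac{\int_0^{x_2}m_2(x_1,\cdot)}{m_1(x_1)},\ \frac{\int_0^z\varrho^2(x_1,x_2,\cdot)}{m_2(x_1,x_2)}\Big)
\]
is a diffeomorphism of $\R^3$ with Jacobian $\varrho^2/m_0$. It turns the three period translations into the unit translations. It sends the planes $x_j\in2\pi\Z$ and $z=0$ to the planes $y_j\in\Z$ and $y_3=0$, and $|y_3-z/p|\le1$. Put
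\[
A=(D\Theta\,A_0\,D\Theta^T)\circ\Theta^{-1},\qquad\Phi=(\varphi/\varrho)\circ\Theta^{-1}.
\]
Then $A$ is a smooth $\Z^3$-periodic conductivity, and $-\dv(A\nabla\Phi)=\Lambda\Phi$ for $y_3>0$.

For $N>3$, add an identity block to $A$, multiply $\Phi$ by $\sin(2\pi y_j)$ in each new variable, adjust $\Lambda$, and list the direction of decay last. In all cases $\Phi$ is $1$-periodic in $y_1,\dots,y_{N-1}$, and it vanishes when one of these is an integer or $y_N=0$. By interior estimates,
\[
|\Phi|+|\nabla\Phi|\le C\exp(-e^{cy_N}).
\]

\smallskip
\textit{Step 3. The solution of \eqref{eq}.}
Let $1/\e$ be an integer. Take $u_0=\chi(x_N)\Phi(x/\e)$, where $\chi$ is now a smooth function equal to $1$ on $[0,d/2]$ and to $0$ on $[d,1]$. For either choice of $\Omega$, $u_0$ belongs to the domain of $H_\e$ and vanishes on $\omega$. Moreover $\|u_0\|\ge c\sqrt\e$ and, for small $\e$,
\[
\|(H_\e-\Lambda\e^{-2})u_0\|\le\exp(-e^{c/\e}).
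\]
By Duhamel's formula, for $0\le t\le T$,
\[
\|u(t)-e^{-\Lambda t/\e^2}u_0\|\le e^{C/\e^2}\exp(-e^{c/\e}).
\]
Thus $\|u(T)\|\ge e^{-C/\e^2}$, while $\|u(t)\|_\omega\le e^{C/\e^2}\exp(-e^{c/\e})$. The theorem follows, with a smaller $c$.\qed

\section{Appendix: Proof of (\ref{moll})}

Let $\mathbf A=\operatorname{diag}(A,1)$, viewed on $\T^{N+1}$, and put $\mathcal L(k)=(\nabla+k)\cdot\mathbf A(\nabla+k)$ for $k\in\mathbb C^{N+1}$. The operator $\mathcal L(0)$ is invertible on functions of mean zero. So, for small $k$, there is a unique periodic $\phi_k$ of mean one such that $\mathcal L(k)\phi_k$ is a constant $m(k)$. Both $\phi_k$ and $m(k)$ are holomorphic in $k$ and real for real $k$, with $\phi_0=1$ and $m(0)=0$.

The transpose of $\mathcal L(k)$ is $\mathcal L(-k)$. Hence
\[
m(k)=\int\phi_{-k}\,\mathcal L(k)\phi_k=\int\phi_k\,\mathcal L(-k)\phi_{-k}=m(-k).
\]
For real $k$, the field $(\nabla+ik)\phi_{ik}$ has mean $ik$, and so
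\[
-m(ik)=\int\mathbf A(\nabla+ik)\phi_{ik}\cdot\overline{(\nabla+ik)\phi_{ik}}\ge c|k|^2 .
\]
Thus $m(k)=\bar{\mathbf A}k\cdot k+O(|k|^4)$ with $\bar{\mathbf A}$ positive definite. By uniqueness, $\phi_k$ does not depend on the last variable, $m$ is even in $k_{N+1}$, and $m(0,k_{N+1})=k_{N+1}^2$. Therefore $\bar{\mathbf A}=\operatorname{diag}(\bar A,1)$.

Let $\sum_{|\beta|\le3}\chi_\beta k^\beta$ be the Taylor polynomial of $\phi_k$. Its coefficients are smooth. Its image under $\mathcal L(k)$ is $\bar{\mathbf A}k\cdot k+\sum_{|\beta|=4,5}c_\beta k^\beta$, with smooth periodic $c_\beta$. Replacing $k$ by $\nabla$ and rescaling, we get, for every smooth $\zeta$,
\[
\mathcal L_\e\sum_{|\beta|\le3}\e^{|\beta|}\chi_\beta(\cdot/\e)\partial^\beta\zeta
=\dv(\bar{\mathbf A}\nabla\zeta)+\sum_{|\beta|=4,5}\e^{|\beta|-2}c_\beta(\cdot/\e)\partial^\beta\zeta .
\]
Take $\zeta=\zeta_\delta(\cdot-z)$ and integrate against $W$. The left side gives zero. Since $\delta\ge\e$, \eqref{moll} follows.\qed

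\end{document}
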